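\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainagain}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[Lefschetz pencils have a common stabilization]{Lefschetz pencils on a symplectic 4--manifold have a common stabilization}
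\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two Lefschetz pencils on a closed 4--manifold determine the same symplectic structure, up to isotopy and scale, if and only if they have a common stabilization. The main step is to show that every Lefschetz pencil stabilizes to one of Donaldson's approximately holomorphic pencils. It follows that closed rational symplectic 4--manifolds are classified by positive factorizations of boundary multitwists modulo three moves.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A combinatorial description of a class of manifolds has two halves. Every manifold should have such a description, and there should be moves relating any two descriptions of the same manifold. Gay and Kirby proved both halves for trisections of smooth 4--manifolds~\cite{GK}, and the Giroux correspondence does the same for open books on contact 3--manifolds~\cite{Giroux}. This article concerns the second half for closed symplectic 4--manifolds.

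Lambert-Cole, Meier and Starkston constructed trisections compatible with a symplectic form, and asked for a symplectic version of the common stabilization theorem of Gay and Kirby~\cite[Section~2]{LMS}. Their construction starts from a branched covering of $\CP^2$ in good position with respect to a pencil of lines~\cite{Auroux,AK}, and this pencil pulls back to a Lefschetz pencil on the 4--manifold. The uniqueness problem has been open even for this underlying structure, and it is for Lefschetz pencils that we solve it.

Gompf showed that a Lefschetz pencil $f$ determines an isotopy class $\Omega(f)$ of symplectic forms, Poincar\'e dual to the fiber~\cite{Gompf}. Conversely, Donaldson showed that an integral symplectic form $\omega$ gives rise to pencils with fiber dual to $k[\omega]$ for all large $k$, and that these are asymptotically unique~\cite{Don99}. This uniqueness applies only to sequences of pencils satisfying his analytic estimates. It says nothing about a pencil given by a word in Dehn twists, and one manifold can carry many inequivalent pencils~\cite{Baykur,LS}.

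Smith~\cite{Smith} and Auroux--Katzarkov~\cite{AKdouble} described how a Donaldson pencil changes when $k$ is doubled. Auroux and Katzarkov asked whether every pencil becomes a Donaldson pencil after stabilization~\cite[Section~1.2]{AKdouble}. Gompf conjectured that the fibers of $\Omega$, taken up to scale, are given by a topologically defined equivalence relation~\cite[Conjecture~1.5]{Gompf}. He proposed that this relation should be generated by operations $\sigma_k$ satisfying
\begin{equation}\label{eq:laws}
\sigma_k\circ\sigma_l=\sigma_{kl},\qquad \Omega\circ\sigma_k=k\,\Omega .
\end{equation}

We define such operations in Section~\ref{sec:stab}. The \emph{stabilization} $\sigma_kf$ is obtained by adding $k-1$ copies of a regular fiber to every member of $f$ and perturbing near that fiber. For a pencil of genus $g$ with $n$ base points it is defined whenever $kn>2g$, and after one stabilization it is defined for every $k$. Our main result proves Gompf's conjecture, in the form he proposed, for Lefschetz pencils on 4--manifolds.

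\begin{theorem}\label{thm:main}
Let $f$ and $f'$ be Lefschetz pencils on a closed 4--manifold $X$. Then $\Omega(f)$ and $\Omega(f')$ agree up to a positive scale factor if and only if $\sigma_kf$ and $\sigma_lf'$ are isotopic for some $k$ and $l$.
\end{theorem}

We deduce it from the following answer to the pencil version of the question of Auroux and Katzarkov.

\begin{theorem}\label{thm:don}
Let $f$ be any Lefschetz pencil on $X$. For all sufficiently large $k$, the stabilization $\sigma_kf$ is isotopic to the Donaldson pencil of degree $k$ for $\Omega(f)$.
\end{theorem}

On monodromy factorizations, stabilization takes the form $W\mapsto\iota(W)\,U$. Here $\iota$ is an embedding of surfaces, $U$ is a positive word, and both depend only on $g$, $n$ and $k$ (Proposition~\ref{prop:word}). This gives a counterpart of the Giroux correspondence for closed symplectic 4--manifolds.

\begin{corollary}\label{cor:class}
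Closed connected symplectic 4--manifolds with rational symplectic class, up to symplectomorphism and scale, are in bijection with admissible positive factorizations of boundary multitwists, up to Hurwitz moves, simultaneous conjugation and stabilization.
\end{corollary}

To prove Theorem~\ref{thm:don}, write $f=[s_0:s_1]$ for sections of a line bundle $L$, and let $\xi$ be a pair of sections of $L^k$ defining a Donaldson pencil. We study the family
$$\xi+e^{kc/2}\,s_0^{k-1}(s_0,s_1).$$
On one side of the hypersurface $|s_0|^2=e^{-c}$ the second term dominates and we see $f$. On the other side we see the Donaldson pencil. As $c$ increases, this hypersurface sweeps across $X$ and pushes the Donaldson pencil into a neighborhood of one fiber of $f$.

Donaldson's uniform estimates are lost near the hypersurface. We therefore arrange that the geometry there is K\"ahler at all times. The errors in the Cauchy--Riemann equation are then exponentially small in $k$, and a polynomial amount of transversality is enough.

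Section~\ref{sec:nearly} develops the analysis of such pairs, and Section~\ref{sec:kahler} constructs the K\"ahler structures. The theorems are proved in Section~\ref{sec:proof}. We end with examples and consequences in Section~\ref{sec:examples}.

\section{Pencils, equivalence, and remaining questions}
\label{sec:defs}

Throughout, $X$ is a closed, connected, oriented, smooth 4--manifold. It is convenient to describe pencils by sections.

\begin{definition}\label{def:pencil}
A \emph{Lefschetz pencil} on $X$ is a pair $s=(s_0,s_1)$ of sections of a complex line bundle $L$, with zero set $B$ and associated map $f=[s_0:s_1]\colon X\setminus B\to\CP^1$, such that
\begin{enumerate}
\item $B$ is nonempty and consists of transverse, positive zeros;
\item near each critical point there is an oriented chart in which $f$ is holomorphic with a nondegenerate critical point; and
\item after its critical points are removed, each component of each \emph{fiber} $f^{-1}(y)\cup B$ meets $B$.
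\end{enumerate}
Its \emph{type} is $(g,n)$, where $g$ is the genus of a regular fiber and $n=|B|$. Two pencils are \emph{isotopic} if, after identifying their line bundles, they are joined by a smooth family of pencils.
\end{definition}

We usually denote the pencil by $f$. A frame of $L$ near a base point turns $s$ into a chart $(z_0,z_1)$ in which $f=[z_0:z_1]$, so this is the usual notion. Condition (3) is Gompf's, and is needed for the fiber class to be dual to a symplectic form.

We say that $f$ is \emph{$\omega$--tame} if every point of $X$ has a neighborhood with an $\omega$--tame almost complex structure for which $f$ is pseudoholomorphic. At a regular point this just says that $\omega$ is positive on the fiber. If $[\omega]$ is a positive multiple of $c_1(L)$, then tameness implies (3), because the area of a component is proportional to its number of base points.

\begin{theorem}[{\cite[Theorems 1.1 and 2.11]{Gompf}}]\label{thm:gompf}
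Let $f$ be a Lefschetz pencil. There are almost complex structures that make $f$ pseudoholomorphic and are standard in the charts at $B$, and each of them is tamed by a symplectic form in the class $c_1(L)$. All symplectic forms $\omega$ in this class for which $f$ is $\omega$--tame lie in one isotopy class $\Omega(f)$, which depends only on the isotopy class of $f$.
\end{theorem}

Adding small constants to $f$ near its critical points makes the critical values distinct. This can also be done in one-parameter families, since a collision has real codimension two. The vanishing cycles $c_1,\dots,c_m$ then give a factorization
$$t_{c_1}\cdots t_{c_m}=t_\partial$$
of the boundary multitwist on the surface $\Sigma_g^n$ of genus $g$ with $n$ boundary components. We call a factorization \emph{admissible} if no $c_i$ is null-homologous in $\Sigma_g^n$; this is condition (3). Pencils up to diffeomorphism and isotopy correspond bijectively to admissible factorizations up to Hurwitz moves and simultaneous conjugation, where conjugation may permute the boundary components~\cite{Kas,GS,BH}.

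The following questions are not settled here. The first is from~\cite{AKdouble} and~\cite{LMS}.

\begin{question}
Does the analog of Theorem~\ref{thm:main} hold for symplectic branched coverings of $\CP^2$, and for Weinstein trisections?
\end{question}

\begin{question}
Stabilization preserves the ray of $[\omega]$. What further moves relate pencils whose symplectic forms are only deformation equivalent?
\end{question}

\section{Stabilizing a pencil}
\label{sec:stab}

Fix a pencil $f$ of type $(g,n)$. After a linear change of $s$, we may assume that $F=s_0^{-1}(0)$ is a regular fiber. Put $u=s_1/s_0$.

\subsection{Holomorphic models near a fiber}

\begin{definition}
A \emph{model} for $f$ consists of a neighborhood $N$ of $F$ containing no critical points, a complex structure on $N$, and a holomorphic structure on $L|_N$ for which $s$ is holomorphic. It is \emph{$k$--ample} if there is a finite dimensional space $A\subset H^0(N,L^k)$ that has no common zero on $F$ and immerses $F$ in projective space.
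\end{definition}

\begin{example}\label{ex:linear}
Choose frames of $L$ at the base points, giving charts $(z_0,z_1)$. Choose a complex structure on $F$ for which $z_1$ is holomorphic near $B$. Finally choose a retraction $\rho\colon N\to F$ equal to $(z_0,z_1)\mapsto z_1$ near $B$.

Then $L_F=L|_F$ is the holomorphic bundle $\cO(B)$, with canonical section $b=s_1|_F$. For small $N$ there is an isomorphism $L\cong\rho^*L_F$ taking $s_1$ to $\rho^*b$, and $(\rho,s_0)$ embeds $N$ in the total space $T$ of $L_F$. This embedding carries $s$ to $(w,b)$, where $w$ is the tautological section. We call the resulting model \emph{linear}.

If $kn>2g$, then $L_F^k$ is very ample, so a linear model is $k$--ample with $A=H^0(F,L_F^k)$. The germs of the three choices form a connected space. Since $H^1(F,L_F^k)=0$, the spaces $A$ form a vector bundle along any path of choices.
\end{example}

A holomorphic pair is \emph{Lefschetz} on a set if its zeros there are transverse and its critical points there are nondegenerate.

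\begin{lemma}\label{l:generic}
In a $k$--ample model, let $V$ be any finite dimensional space of holomorphic sections of $L^k$ containing $A$ and the monomials $s_0^js_1^{k-j}$. After shrinking $N$ independently of $V$, the following holds for each compact $K\subset N$. The pairs in $V^2$ that are not Lefschetz on $K$ form a closed set, contained in a countable union of submanifolds of real codimension at least two. No shrinking is needed for a linear model.
\end{lemma}

\begin{proof}
Near a point of $F$, choose $q,q'\in A$ such that $q\ne0$ and $q'/q$ is a coordinate on $F$. Choose a frame $e$ with $e^k=q$, and a nonvanishing holomorphic vector field $v$ annihilating $q'/q$. Then $v$ is transverse to $F$, so $v(s_0/e)\neq0$ near $F$. In a linear model $v$ is vertical and this holds on all of $T$. The monomials of degree $k$ immerse $\C^2\setminus0$. Hence the map to projective space given by $V$ is an immersion off $B$ and has nonzero derivative at $B$.

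The rest is the classical dimension count. Off $B$, the pairs with a non-transverse zero at a given point have complex codimension three, and the pairs vanishing at a point of $B$ have codimension two. The set of $(x,q)\in(N\setminus B)\times V$ with $q(x)=0$ and $dq(x)=0$ is a complex manifold of dimension $\dim V-1$. Its projection to $V$ is an immersion exactly where the Hessian of $q$ is nondegenerate. So the sections with a degenerate singular point off $B$ have complex codimension at least two, as do those singular at a point of $B$. The pairs whose pencil contains such a section therefore have complex codimension at least one.
\end{proof}

\subsection{The stabilization operation}

Fix a $k$--ample model as in Lemma~\ref{l:generic}. Let $N_1\subset N$ be a compact neighborhood of $F$, and let $\beta$ be a cut-off function supported in $N$ and equal to $1$ near $N_1$. We call $\supp\beta\setminus\Int N_1$ the \emph{collar}. For $P,Q\in H^0(N,L^k)$, consider the pair of sections of $L^k$ over $X$ given by
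\begin{equation}\label{eq:stab}
s^{P,Q}=\bigl(s_0^k+\beta P,\ s_0^{k-1}s_1+\beta Q\bigr).
\end{equation}
Outside $\supp\beta$ it defines the map $f$.

At a regular point, the complex structures making $df$ complex linear form a contractible space. So the complex structure near $\supp\beta$ extends to an almost complex structure as in Theorem~\ref{thm:gompf}. Let $\omega$ be a taming form in the class $c_1(L)$. There is $\eps_0>0$, independent of $k$, with the following property: if $p,q$ have $C^1$--norm less than $\eps_0$ on the collar, then $1+p\ne0$ and $[1+p:u+q]$ is a submersion with symplectic fibers there.

Call $(P,Q)$ \emph{small} if $\beta P/s_0^k$ and $\beta Q/s_0^k$ satisfy this bound, and \emph{good} if $s^{P,Q}$ is Lefschetz on $N_1$. By Lemma~\ref{l:generic} there are good pairs arbitrarily close to zero. For a small good pair, $s^{P,Q}$ is an $\omega$--tame Lefschetz pencil.

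\begin{definition}
For $kn>2g$, the \emph{stabilization} $\sigma_kf$ is the pencil $s^{P,Q}$ given by a small good pair in a $k$--ample model. We also set $\sigma_1f=f$.
\end{definition}

By adjunction, the type $(g',n')$ of $\sigma_kf$ is given by
\begin{equation}\label{eq:type}
n'=k^2n,\qquad 2g'-2=k(2g-2-n)+k^2n .
\end{equation}
If $kn>2g$ then $n'>g'$, so every further stabilization is defined.

\begin{proposition}\label{prop:laws}
The isotopy class of $\sigma_kf$ depends only on $k$ and the isotopy class of $f$, and the identities \eqref{eq:laws} hold.
\end{proposition}

\begin{proof}
Fix the model, $N_1$, $\beta$ and $\omega$. Any two small good pairs lie in $V^2$ for some $V$ as in Lemma~\ref{l:generic}. The small pairs form a convex open subset of $V^2$, which the pairs that are not good do not disconnect. So the two pencils are isotopic. To compare two choices of $(N_1,\beta,\omega)$, take a good pair very close to zero and interpolate linearly between the cut-off functions. Thus the isotopy class depends only on the germ of the model.

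Being small and good are open conditions. So the isotopy class is constant along any smooth path of pencils and models over which the sections in $A$ extend. By Example~\ref{ex:linear}, all linear models give the same class. This class is unchanged by isotopies of $f$, including those that change the regular fiber.

An arbitrary $k$--ample model is joined to a linear one by deformation to the normal cone. Blow up $N\times\C$ along $F\times0$ and delete the proper transform of $N\times0$. The fiber over $t\ne0$ is $N$, and the fiber over $0$ is $T$. The pair $(s_0/t,s_1)$ extends over $t=0$ as $(w,b)$, and a section in $A$ extends as the pullback of its restriction to $F$. The construction of Example~\ref{ex:linear}, with parameter $t\in[0,1]$, smoothly identifies the germs of all these pairs along $F$. This gives the required path of $k$--ample models.

Since $\sigma_kf$ is $k\omega$--tame and $[k\omega]=c_1(L^k)$, we have $\Omega(\sigma_kf)=k\Omega(f)$.

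Finally, construct $\sigma_lf=[s_0':s_1']$ in a linear model, using a generic pair $(P,Q)$ very close to zero. Then $F'=\{s_0'=0\}$ is a smooth curve in $N_1\setminus B$. Sections of $L^{kl}$ immerse $T\setminus B$, so a neighborhood of $F'$ in $T$ is a $k$--ample model for $\sigma_lf$. Hence $\sigma_k\sigma_lf$ is given by
$$(s_0')^{k-1}s'+\beta'\,(P',Q'),$$
where $\beta'$ is supported near $F'$ and $(P',Q')$ is holomorphic on $T$ and as close to zero as we like.

We may replace $\beta'$ by $\beta$. Indeed, the linear interpolation is holomorphic near the critical points of $\sigma_lf$, is constant near $F'$, and is elsewhere a small perturbation of a submersion. Near $N_1$ the resulting pair equals $s_0^{kl-1}s+(P'',Q'')$, with $(P'',Q'')$ holomorphic on $T$ and small. On the collar, both this pair and $s^{P'',Q''}$ have the form $s_0^{kl}(1+p,u+q)$ with $p,q$ small. Interpolating linearly gives an isotopy to $\sigma_{kl}f$.
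\end{proof}

The next statement extends to all degrees the universality of doubling found in~\cite{Smith,AKdouble}.

\begin{proposition}\label{prop:word}
For $kn>2g$ there are an embedding $\iota\colon\Sigma_g^n\to\Sigma_{g'}^{n'}$ and a positive word $U$ in Dehn twists, depending only on $(g,n,k)$, such that if $f$ has factorization $t_{c_1}\cdots t_{c_m}$, then $\sigma_kf$ has factorization $t_{\iota(c_1)}\cdots t_{\iota(c_m)}\,U$.
\end{proposition}

\begin{proof}
Fix one pointed Riemann surface $(F,B)$ of type $(g,n)$. Let $N_0\subset T$ be the union of $\{|u|\ge1\}$ with small bidisks about the base points. The pencil with a given factorization is obtained by gluing $N_0$ to the Lefschetz fibration $Y\to\{|u|\le1\}$ with fiber $\Sigma_g^n$ and vanishing cycles $c_i$.

Fix $\beta$ supported in $\Int N_0$, and a good pair $(P,Q)$ so close to zero that all smaller good pairs give the same fibration on $N_0$ up to isotopy. Choose a disk $D\subset\{|u|<1\}$ containing no critical value of $s^{P,Q}|_{N_0}$. None of these choices involves the $c_i$.

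Now build $Y$ with all its critical values in $D$. On $Y$ the stabilization equals $f$. So over $D$ it is the union of $Y|_D$ with a trivial fibration, and this contributes the twists $t_{\iota(c_i)}$. Over the complement of $D$ it is independent of the $c_i$, and this contributes $U$.
\end{proof}

\section{Nearly holomorphic pairs give pencils}
\label{sec:nearly}

In this section we set up Donaldson's construction in a form that keeps track of the better estimates available where the almost complex structure is integrable.

Let $L$ be a Hermitian line bundle over $(X,\omega)$ with a connection of curvature $-2\pi i\omega$. Let $I_\tau$, $\tau\in[0,1]$, be a smooth family of compatible almost complex structures. Let $\cK\subset X\times[0,1]$ be a compact set, possibly empty, near which $I_\tau$ is integrable. Unless stated otherwise, distances and derivatives on $X$ are measured in $k$ times a fixed metric. The letter $C$ denotes constants independent of $k$, which is always large.

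\subsection{Peak sections and transversality}

For each $(x,\tau)$, choose a chart $z$ with values in $(T_xX,I_\tau)\cong\C^2$ and a frame $e$ of $L$, on a neighborhood of $x$ of fixed size. We require $z(x)=0$, $dz_x=\mathrm{id}$ and, in the unscaled metric,
$$|e|=\exp\bigl(-\tfrac\pi2|z|^2+O(|z|^3)\bigr),\qquad\nabla e=O(|z|),\qquad\dbar e=O(|z|^2).$$
Such data exist by~\cite[Section~2]{Don96}, and depend smoothly on $(x,\tau)$ and the unit vector $e(x)$. Near $\cK$ we can take $z$ and $e$ to be holomorphic. All the conditions are convex in $z$ and $\log e$, so the two choices can be joined by a partition of unity in $(x,\tau)$.

For $p\in X$ and a multi-index $m$ with $|m|\le2$, let $\psi_{p,m}$ be the section $(\sqrt k\,z)^me^k$ centered at $p$, cut off at a small radius that is fixed in the unscaled metric. The standard estimates are as follows, where $d$ is the distance to $p$.
\begin{itemize}
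\item $\psi_{p,m}$, $\partial_\tau\psi_{p,m}$ and their derivatives are $O(e^{-d^2/C})$.
\item $\dbar\psi_{p,m}$ and its derivatives are $O(k^{-1/2}e^{-d^2/C})$.
\item On a neighborhood of $\cK$, $\dbar\psi_{p,m}$ and its derivatives are $O(e^{-k/C})$.
\end{itemize}
The bound on $\partial_\tau\psi_{p,m}$ uses $\partial_\tau\log e=O(|z|^2)$. The last bound holds because only the cut-off contributes.

Let $\Pi\subset X$ be a maximal $1$--separated set. For bounded coefficients $a_{p,m}\in\C^2$, put
$$\Psi_\tau(a)=\sum_{p\in\Pi,\ |m|\le2}a_{p,m}\,\psi_{p,m}.$$
This pair is \emph{asymptotically holomorphic}: it is bounded and its $\dbar$ is $O(k^{-1/2})$, in each $C^j$--norm. Near $\cK$ its $\dbar$ is $O(e^{-k/C})$.

Given a pair $\xi$ of sections of $L^k$ and a point $(x,\tau)$, write $\xi=(P,Q)e^k$ in the coordinate $\zeta=\sqrt k\,z$. Let $j(\xi)\in\C^{12}$ be the value of $(P,Q)$ at $0$ together with its first and second complex derivatives. Let $Z\subset\C^{12}$ be the cone
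\begin{equation}\label{eq:Z}
\det(\partial P,\partial Q)=0,\quad P\,\partial Q-Q\,\partial P=0,\quad\det(P\Hess Q-Q\Hess P)=0 .
\end{equation}
A holomorphic pair is Lefschetz at a point exactly when its jet is not in $Z$. In particular $Z$ is invariant under holomorphic changes of chart and frame. Considering the cases $(P,Q)=0$ and $(P,Q)\neq0$ separately shows that $Z$ has complex codimension three. We put
$$\delta(\xi)=\operatorname{dist}(j(\xi),Z),$$
which is a function of $(x,\tau)$.

\begin{lemma}\label{l:prob}
Fix $\theta>0$, and choose the $a_{p,m}$ independently and uniformly in the ball of radius $\theta$. For every pair $\xi$, every point $(x,\tau)$ and every $\rho>0$, the probability that $\delta(\xi+\Psi_\tau(a))<\rho$ at $(x,\tau)$ is at most $C\rho^6$. The constant does not depend on $\xi$.
\end{lemma}

\begin{proof}
Take $p\in\Pi$ within distance $1$ of $x$, and fix all coefficients except those at $p$. Near $x$, the $\psi_{p,m}$ are, up to $O(k^{-1/2})$, a basis of the polynomials of degree at most two multiplied by a holomorphic function bounded above and below. So the jet is an affine isomorphism of the remaining twelve coefficients, and its linear part and the inverse are uniformly bounded. The $\rho$--neighborhood of an algebraic set of real codimension six has volume at most $C\rho^6$ in any ball of fixed radius~\cite{Wongkew}.
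\end{proof}

The next lemma is a form of the transversality theorems of~\cite{Don99,AurouxET}. We need the perturbation to have the particular form $\Psi_\tau(a)$, so we give a short proof. It uses the Lov\'asz local lemma~\cite{EL}: if each of finitely many events has probability at most $p$ and is independent of the collection of all but $d\ge1$ of the others, and $4pd\le1$, then with positive probability none of them occurs.

\begin{lemma}\label{l:uniform}
Let $\xi_\tau$ be a family of pairs such that $\xi_\tau$ and $\partial_\tau\xi_\tau$ are bounded in $C^3$ uniformly in $k$. For each $\theta>0$ there is $\eta>0$ such that, for all large $k$, there are coefficients $|a_{p,m}|\le\theta$ with $\delta(\xi_\tau+\Psi_\tau(a))\ge\eta$ on $X\times[0,1]$.
\end{lemma}

\begin{proof}
The function $\delta(\xi_\tau+\Psi_\tau(a))$ has a Lipschitz constant $C_1$ independent of $k$ and $a$. Let $\rho$ be small and put $R=\log(1/\rho)$. Choose a maximal $\rho$--separated subset of $X\times[0,1]$. For a point $y=(x,\tau)$ of this subset, let $\delta_y$ be the value of $\delta$ at $y$ computed using only those $p\in\Pi$ within distance $R$ of $x$. The omitted terms contribute $O(e^{-R^2/C})$, which is less than $\rho$.

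Choose $a$ at random. By the proof of Lemma~\ref{l:prob}, the event $\delta_y<(C_1+2)\rho$ has probability at most $C\rho^6$. It shares coefficients with at most $CR^4\rho^{-5}$ of the other events. Since $\rho R^4\to0$, the local lemma applies for some $\rho$ independent of $k$. If none of the events occurs, then $\delta\ge\rho$ everywhere.
\end{proof}

\subsection{Straightening}

A nearly holomorphic pair must be modified near its critical points before it is a pencil. We use Donaldson's modification~\cite{Don99}, at a scale that is allowed to vary over $X$.

Let $f$ be the map defined by a pair $\xi$. Call $x$ \emph{exceptional} if $\xi(x)\ne0$ and $|\partial f|\le|\dbar f|$ at $x$. Away from the zeros and the exceptional points, $f$ is a submersion with symplectic fibers. Conversely, a regular point at which $\omega$ is positive on the fiber is not exceptional.

\begin{definition}
Let $\Lambda\ge2$ and $\eps\ge0$. A pair $\xi=(P,Q)e^k$ is \emph{$(\Lambda,\eps)$--regular} at $x$ if, after dividing it by a positive constant, we have $\delta(\xi)\ge1/\Lambda$ at $x$ and, on the ball $|\zeta|\le1/\Lambda$,
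$$\|(P,Q)\|_{C^4}\le\Lambda,\qquad\|\dbar(P,Q)\|_{C^3}\le\eps,\qquad\|I_\tau-i\|_{C^3}\le\eps .$$
\end{definition}

\begin{lemma}\label{l:straight}
There is a constant $C_0$ with the following property. Let $\xi_t$ be a smooth family of pairs, with $\tau=\tau(t)$. Let $r(x,t)$ be a smooth positive function with $|d\log r|\le1$ along $X$. Suppose that at every zero and every exceptional point $x$, the pair $\xi_t$ is $(\Lambda,\eps)$--regular for some $\Lambda$ and $\eps$ with
\begin{equation}\label{eq:scale}
\Lambda^{C_0}\eps\le r(x,t)\le\Lambda^{-C_0}.
\end{equation}
Then the \emph{straightenings} of the $\xi_t$, defined below, form an isotopy of $\omega$--tame Lefschetz pencils.

If $\xi_t$ and the chart are holomorphic on the ball of radius $2r$ about each exceptional point, then $\xi_t$ is itself a Lefschetz pencil, isotopic to its straightening.
\end{lemma}

\begin{proof}
In this proof $C$ denotes universal constants, and $C_0$ is chosen large compared with all of them. By the {\L}ojasiewicz inequality and homogeneity, at a point of regularity one of the three expressions in \eqref{eq:Z} has norm at least $\Lambda^{-C}$.

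At a zero of $\xi_t$ it must be the first. So $(P,Q)$ is an oriented chart, and the complex structure it defines is within $\Lambda^C\eps$ of $I_\tau$ at the zero. Hence the zero is transverse and positive, and $f$ is $\omega$--tame near it. In particular exceptional points do not accumulate at zeros, so they form a compact subset of $X\times[0,1]$.

At an exceptional point $x$, make a unitary change of the pair so that $Q(0)=0$. Then $|\partial Q|\le|\dbar Q|\le\eps$ at $0$. The first two expressions in \eqref{eq:Z} are thus $O(\Lambda\eps)$, so the third is at least $\Lambda^{-C}$. It follows that $|P(0)|\ge\Lambda^{-C}$ and that the inverse of $\Hess Q$ has norm at most $\Lambda^C$.

On a ball of radius $\Lambda^{-C}$, the function $f=Q/P$ therefore has $C^4$--norm at most $\Lambda^C$. At the origin $|\partial f|\le\Lambda^C\eps$, and the real derivative of $\partial f$ is within $\Lambda^C\eps$ of $\Hess Q/P$. By the inverse function theorem, $\partial f$ has exactly one zero $p$ in a ball of radius $\Lambda^{-C}$. This zero is nondegenerate and lies within $\Lambda^C\eps$ of $x$. By \eqref{eq:scale} and the bound on $d\log r$, the point $x$ lies in the ball of radius $r(p,t)$ about $p$.

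Each zero $p$ of $\partial f$ is itself exceptional. So the zeros move smoothly with $t$, and the balls of radius $2r(p,t)$ about them are disjoint. Work in the chart at $p$, with $Q(0)=0$, and let $q$ be the holomorphic quadratic term in the Taylor series of $f$. Then
$$|dq|\ge\Lambda^{-C}|\zeta|,\qquad|d(f-q)|\le\Lambda^C(\eps+|\zeta|^2).$$
Let $\chi$ vanish on $[0,1]$ and equal $1$ on $[2,\infty)$. The straightening is obtained by replacing $f$, near each $p$, by
$$\tilde f=q+\chi(|\zeta|/r)\,(f-q),\qquad r=r(p,t),$$
that is, by replacing $Q$ by $P\tilde f$. On $r\le|\zeta|\le2r$ we have $|d(\tilde f-q)|\le\Lambda^C(\eps+r^2)$, which is much smaller than $|dq|$ by \eqref{eq:scale}. So the fibers are smooth and symplectic there. On $|\zeta|\le r$ the map is $q$, and the complex structure of the chart is tame. Thus we have a smooth family of $\omega$--tame pencils.

If $f$ is holomorphic in the chart, the same estimates hold with $\eps=0$. They show that $(1-\lambda)\tilde f+\lambda f$ is an $\omega$--tame Lefschetz pencil for $0\le\lambda\le1$.
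\end{proof}

\subsection{Donaldson pencils}

Fix one compatible almost complex structure. Suppose that $\xi$ is an asymptotically holomorphic sequence of pairs with $\delta(\xi)\ge\eta$ for some $\eta>0$ independent of $k$. This holds for the sequences constructed in~\cite{Don99}. Then $\xi$ is regular everywhere with $\Lambda=O(1)$ and $\eps=O(k^{-1/2})$. Its straightening with $r=k^{-1/4}$ is called the \emph{Donaldson pencil} of degree $k$. We include the proof of Donaldson's theorem in this setting.

\begin{proposition}[\cite{Don99}]\label{prop:don}
Such sequences exist. Any two of them, for the same topological line bundle and isotopic symplectic forms, give isotopic pencils for all large $k$.
\end{proposition}

\begin{proof}
Existence is Lemma~\ref{l:uniform} with $\xi_\tau=0$.

For uniqueness, join the two connections by a path $\nabla-2\pi i\alpha_\tau$ whose curvature forms $\omega_\tau$ are symplectic. Define $v_\tau$ by $\iota_{v_\tau}\omega_\tau=-\dot\alpha_\tau$. The flow of the horizontal lift of $v_\tau$ identifies all these connections, so we may assume that they are equal.

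Join the two almost complex structures, and the two systems of charts, by a path that is constant on $[0,\frac13]$ and $[\frac23,1]$. Let $\xi_\tau$ scale the first sequence down to zero on the first interval, vanish in the middle, and scale up to the second sequence on the last interval. Apply Lemma~\ref{l:uniform} with $\theta$ so small that $\Psi_\tau(a)$ can be scaled to zero at both ends while $\delta$ stays bounded below. Lemma~\ref{l:straight} gives the isotopy.
\end{proof}

\section{Making a pencil holomorphic near a hypersurface}
\label{sec:kahler}

A pencil cannot in general be made holomorphic on all of $X$. We show that it can be made holomorphic on either side of a level set of $|s_0|$, and that one can pass from one side to the other while keeping it holomorphic near the level set.

\begin{proposition}\label{prop:kahler}
Let $f$ be a Lefschetz pencil. There exist a symplectic form $\omega$, a Hermitian connection on $L$ of curvature $-2\pi i\omega$, a family $s_\tau=(s_{0,\tau},s_{1,\tau})$ of $\omega$--tame pencils isotopic to $f$, a family $I_\tau$ of compatible almost complex structures, and $\gamma>0$, with the following properties. Put $\varphi=-\log|s_{0,\tau}|^2$, a function on $X\times[0,1]$ with values in $(-\infty,\infty]$.
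\begin{enumerate}
\item The critical points of $s_\tau$ lie in $\{\varphi<-4\gamma\}$.
\item $I_\tau$ is integrable and $s_\tau$ is holomorphic near a compact set $\cK$ that contains a neighborhood of the critical points, as well as
$$\{\tau=0,\ \varphi\le4\gamma\}\ \cup\ \{|\varphi|\le4\gamma\}\ \cup\ \{\tau=1,\ \varphi\ge-4\gamma\}.$$
\item For $\tau=1$, a neighborhood of $\{\varphi\ge-4\gamma\}$ is a linear model.
\end{enumerate}
\end{proposition}

We construct the complex structures first and the symplectic form afterwards.

\begin{lemma}\label{l:disk}
Let $t_{c_1}\cdots t_{c_m}$ be an admissible factorization on $\Sigma_g^n$. There is a holomorphic Lefschetz fibration $Y$ over a disk, with closed fibers and $n$ disjoint holomorphic sections, whose vanishing cycles in the complement of the sections are $c_1,\dots,c_m$.
\end{lemma}

\begin{proof}
Cap each boundary component of $\Sigma_g^n$ by a disk with three marked points. By admissibility, pinching any $c_i$ gives a stable pointed curve.

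The moduli stack $\overline{\mathcal M}_{g,3n}$ is the quotient of a connected complex manifold $\cH$, carrying a family of stable curves, by a projective linear group~\cite{ACG}. The singular curves form a normal crossing divisor in $\cH$, and a disk transverse to it at a smooth point carries a Lefschetz fibration with one critical point. Since the group is connected, the fundamental group of the complement of the divisor surjects onto the pure mapping class group. We can therefore choose $m$ such disks and join them to a base point by paths along which the vanishing cycles become $c_1,\dots,c_m$.

This defines a continuous map $S\to\cH$, holomorphic on the interior of $S$, where $S\subset\C$ is a central disk joined to $m$ other disks by disjoint arcs. The set $\C\setminus S$ is connected. By Mergelyan's theorem for maps to complex manifolds~\cite{Forstneric}, the map is a uniform limit of maps holomorphic near $S$. A close approximation still meets the divisor once, transversely, in each of the $m$ disks, and nowhere else on $S$. Restrict it to a thin simply connected neighborhood of $S$, uniformize this neighborhood, and keep one section from each triple.
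\end{proof}

\begin{lemma}\label{l:J}
After an isotopy of $f$, there are $d>0$ and almost complex structures $J_\tau$ making $f$ pseudoholomorphic, independent of $\tau$ near $0$ and near $1$, such that
\begin{enumerate}
\item every $J_\tau$ is standard on fixed coordinate balls about the base points;
\item the critical values lie in $\{|u|<1-3d\}$, and every $J_\tau$ is integrable over this disk and over the annulus $\{1-d<|u|<1+d\}$;
\item $J_0$ is integrable over $\{|u|<1+d\}$; and
\item on the union of the balls with $\{|u|>1-d\}$, the structure $J_1$ is a linear model.
\end{enumerate}
\end{lemma}

\begin{proof}
A pencil is determined by its factorization, so it suffices to construct a pencil with these properties and the same vanishing cycles as $f$.

Take $Y$ from Lemma~\ref{l:disk}. Scale the coordinate $u$ on its base so that the base contains the closed unit disk and the critical values lie in the open unit disk. Each section has a Stein tubular neighborhood~\cite{Siu}, so there is a holomorphic fiber coordinate $z_0$ vanishing along it. Let $(F,B)$ be a Riemann surface of type $(g,n)$ with holomorphic coordinates $z_1$ at the points of $B$. The monodromy of $Y$ over the unit circle, relative to $z_0$, is $t_\partial$. Hence there is a trivialization
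$$\Phi\colon F\times S^1\to Y|_{S^1}\qquad\text{with}\qquad z_0\circ\Phi=z_1/u\ \text{ near }B\times S^1 .$$

We may assume that $\Phi(x,u)$ is real analytic in $u$, uniformly in $x$. To see this, embed $Y|_{S^1}$ real analytically in a Euclidean space. Replace $\Phi$ by a long partial sum of its Fourier series in $u$, using a cut-off function of $x$ to leave it unchanged near $B$. Then project to the nearest point of the fiber over $u$.

It follows that $\Phi$ extends to a smooth trivialization over an annulus $1-3d<|u|<1+3d$ that is holomorphic in $u$ for each $x$. It still satisfies $z_0\circ\Phi=z_1/u$ near $B$. In this trivialization, with $x$ a holomorphic coordinate on $F$, the vectors of type $(0,1)$ are spanned by
$$\partial_{\bar u}\qquad\text{and}\qquad\partial_{\bar x}-\mu\,\partial_x .$$
The Beltrami coefficient $\mu$ satisfies $|\mu|<1$ and vanishes near $B$. It is holomorphic in $u$, being a ratio of $x$--derivatives of a function that is holomorphic in $u$.

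Use $\Phi$ to glue $Y|_{\{|u|<1+3d\}}$ to $F\times\{1-3d<|u|\le\infty\}$. Along each section, $(z_0,u)$ and $(z_1,1/u)$ are the standard charts on the blow-up of $\C^2$. Blowing down gives a pencil with the required vanishing cycles. The map $(x,u)\mapsto b(x)/u$ identifies the blow-down of the second piece, with its product complex structure, with a subset of $T$. This identification extends over small balls about the base points.

Let $m_0$ and $m_1$ be functions of $|u|$ with values in $[0,1]$, equal to $1$ for $|u|\le1-2d$ and to $0$ for $|u|\ge1+2d$. Choose them so that $m_0=1$ for $|u|\le1+d$ and $m_1=0$ for $|u|\ge1-d$. Define $J_\tau$ over the annulus by replacing $\mu$ with
$$\bigl((1-\tau)m_0+\tau m_1\bigr)\mu ,$$
and elsewhere by the given complex structures. Wherever the factor in front of $\mu$ is constant, the two vector fields commute and $J_\tau$ is integrable. Finally, reparametrize $\tau$ so that the family is constant near its ends.
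\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kahler}]
We use Thurston's construction, as in~\cite{Gompf}, written in terms of potentials. Take $J_\tau$ from Lemma~\ref{l:J}, and put $d^c\psi=-\frac1{4\pi}d\psi\circ J_\tau$. Choose $\rho$ so that the coordinate balls have radius greater than $3\rho$. Let $X^\circ$ be the complement of the open balls of radius $\rho$.

We first find functions $\psi_\tau$ on $X^\circ$ with $dd^c\psi_\tau(v,J_\tau v)>0$ for all nonzero $v\in\ker df$. By Definition~\ref{def:pencil}(3), a fiber with its base points removed is a Stein curve. Choose holomorphic functions $h_j$ embedding it, and extend them to a neighborhood, holomorphically near the nodes. Then $\sum|h_j|^2$ has the required property along this fiber, and hence for all nearby values of $(u,\tau)$. A partition of unity in $(u,\tau)$ gives $\psi_\tau$.

By compactness, $f^*\omega_{FS}+\eps\,dd^c\psi_\tau$ tames $J_\tau$ on $X^\circ$ for all $\tau$ when $\eps$ is small. Define a Hermitian metric on $L$ outside the balls of radius $3\rho$ by
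$$\varphi=\log\frac{1+|u|^2}2+\eps\psi_\tau .$$
In a ball this reads $\varphi=-\log|z_0|^2+\kappa$ with $\kappa=\log(|z|^2/2)+\eps\psi_\tau$. For small $\eps$, the function $\kappa'=\log(2\rho^2)+\eps|z|^2$ is larger than $\kappa$ near $|z|=\rho$ and smaller near $|z|=3\rho$. We extend the metric using a regularized maximum of $\kappa$ and $\kappa'$ on $\rho\le|z|\le3\rho$, and $\kappa'$ on $|z|\le\rho$. This potential is strictly plurisubharmonic.

There is a unique unitary connection for which $s_0$ and $s_1$ are $J_\tau$--holomorphic. Its curvature is $-2\pi i\omega_\tau$, where $\omega_\tau=dd^c\varphi$ off $F$. By construction $\omega_\tau$ tames $J_\tau$, and it is K\"ahler wherever $J_\tau$ is integrable. Let $I_\tau$ be the compatible structure obtained from the symmetric part of $\omega_\tau(\cdot,J_\tau\cdot)$ by polar decomposition. It equals $J_\tau$ wherever $J_\tau$ is integrable.

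Choose $\gamma$ so that $|\log\frac{1+|u|^2}2|\le5\gamma$ implies $\bigl||u|-1\bigr|<d$, and take $\eps$ so small that $\eps|\psi_\tau|<\gamma$. Properties (1)--(3) then follow from Lemma~\ref{l:J}.

It remains to remove the dependence of the metric and connection on $\tau$. Rescaling $L$ makes the metric constant. The flow used in the proof of Proposition~\ref{prop:don} then makes the connection constant. We pull back $s$ and $I_\tau$ by these maps.
\end{proof}

\section{Deforming a Donaldson pencil to a stabilization}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:don}]
Take the data of Proposition~\ref{prop:kahler}, and note that $\omega$ represents $\Omega(f)$. We apply Section~\ref{sec:nearly} to $I_\tau$ and $\cK$.

By Lemma~\ref{l:uniform} there are bounded coefficients $a$ with $\delta(\Psi_\tau(a))\ge2\eta$. Fix $\theta>0$ so small that
$$\xi_\tau=\Psi_\tau(a+a')$$
satisfies $\delta(\xi_\tau)\ge\eta$ whenever all $|a'_{p,m}|\le\theta$. We will choose $a'$ below.

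Let $\chi$ equal $1$ on $(-\infty,2\gamma]$ and $0$ on $[3\gamma,\infty]$, and put
$$\xi_{\tau,c}=\xi_\tau+\chi(\varphi)\,e^{kc/2}\,s_{0,\tau}^{k-1}s_\tau .$$
We let $(\tau,c)$ run along the following path. First $\tau=0$, and $c$ increases from a negative number $c_-\le\min\varphi-1$ to $0$. Then $c=0$, and $\tau$ increases from $0$ to $1$.

The natural size of $\xi_{\tau,c}$ is
$$M=1+e^{k(c-\varphi)/2}.$$
Call a pair \emph{negligible} if it and its derivatives are pointwise $O(e^{-k/C}M)$.

\smallskip
\emph{Regularity along the path.} We consider three regions.

(a) Suppose $\varphi\ge\gamma$. Here the second term is negligible and $M$ is bounded. So $\xi_{\tau,c}$ is regular with $\Lambda=O(1)$ and $\eps=O(k^{-1/2})$. Where $\gamma\le\varphi\le4\gamma$ we are in $\cK$, so we can take $\eps=O(e^{-k/C})$.

(b) Suppose $\varphi\le\gamma$ and $(x,\tau)\in\cK$. We claim that, for a suitable $a'$, the pair $\xi_{\tau,c}$ is regular here with $\Lambda=k^{O(1)}$ and $\eps=O(e^{-k/C})$.

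The chart, the frame and the second term are holomorphic, and $\dbar\xi_\tau=O(e^{-k/C})$. In the chart at $x$ the second term is
$$\lambda\,G\cdot(1,u)\,e^k ,$$
where $\lambda$ is a constant with $|\lambda|=M(x)-1$, and $G$ is $(s_{0,\tau}/e)^k$ normalized so that $G(0)=1$. On $|\zeta|\le k^{-1/2}$, the $C^4$--norms of $G$ and $1/G$ are $k^{O(1)}$. After dividing by $M(x)$, it therefore remains only to prove that
\begin{equation}\label{eq:poly}
\delta(\xi_{\tau,c})\ge k^{-O(1)}M .
\end{equation}

The function $u$ has only nondegenerate critical points. By compactness, the jet of $(1,u)$ in the coordinate $z$ stays a fixed distance from $Z$. Passing to the coordinate $\zeta$ and multiplying by $G$ are linear automorphisms of $\C^{12}$ that preserve $Z$, and their inverses have norm $k^{O(1)}$. So the second term has $\delta\ge k^{-n_0}(M-1)$ for some constant $n_0$. The jet of $\xi_\tau$ is bounded. Hence \eqref{eq:poly} holds wherever $M\ge k^{n_0+1}$, for every $a'$.

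Let $E$ be the remaining part of region (b), where $M\le k^{n_0+1}$. It is a compact subset of the five dimensional product of $X$ with the path, which we give its unscaled metric. Within distance $1/k$ of $E$ we still have $M=O(k^{n_0+1})$. So $\delta(\xi_{\tau,c})$ has Lipschitz constant at most $k^{n_1}$ there, for some $n_1>0$ independent of $a'$.

Put $\rho=k^{-6n_1-1}$, and cover $E$ by $O(\rho^{-5})$ balls of radius $\rho$ with centers in $E$. Choose $a'$ at random. By Lemma~\ref{l:prob}, the probability that $\delta(\xi_{\tau,c})<2k^{n_1}\rho$ at one of the centers is at most
$$C\rho^{-5}(k^{n_1}\rho)^6=C/k .$$
We fix an $a'$ for which this does not happen. Then $\delta(\xi_{\tau,c})\ge k^{n_1}\rho$ on $E$, which proves \eqref{eq:poly} and the claim.

(c) At every other point, $c=0$, $\varphi<-4\gamma$, and $x$ lies outside a fixed neighborhood of the critical points of $s_\tau$. Here $\xi_\tau$ is negligible. So the map defined by $\xi_{\tau,c}$ is exponentially $C^1$--close to that defined by $s_\tau$, which is a submersion with symplectic fibers. There are no zeros or exceptional points in this region.

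\smallskip
\emph{The isotopy.} Define $r$ by
$$\log r=-\chi(\varphi)\,k^{1/4}-\tfrac14\bigl(1-\chi(\varphi)\bigr)\log k .$$
Then $r=e^{-k^{1/4}}$ where $\varphi\le2\gamma$, and $r=k^{-1/4}$ where $\varphi\ge3\gamma$. Also $|d\log r|=O(k^{-1/4})$. By (a) and (b), the inequality \eqref{eq:scale} holds for large $k$. Lemma~\ref{l:straight} now shows that the straightenings of $\xi_{0,c_-}$ and $\xi_{1,0}$ are isotopic. The estimates above are unaffected by adding a negligible pair, so doing this at either end does not change the isotopy class.

At the start of the path the second term is negligible everywhere, so we may replace $\xi_{0,c_-}$ by $\xi_0$. This pair is regular with $\Lambda=O(1)$, so $r$ can be deformed to the constant $k^{-1/4}$. The start of the isotopy is thus a Donaldson pencil.

\smallskip
\emph{The end of the path.} From now on $\tau=1$ and $c=0$. We regard $\{\varphi\ge-4\gamma\}$ as a compact subset of $T$, and we approximate $\xi_1$ by a pair that is holomorphic on $T$.

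First we extend the metric on $L$ over $T$. Let $\overline T$ be the ruled surface obtained by adding a section at infinity. Choose a metric on $L_F$ of positive curvature, and use it to define $\nu=|w|^{-2}$. The form $dd^c\log\nu$ is the pullback of an area form on $F$. The function $\nu$ is smooth and plurisubharmonic on $\overline T\setminus F$, strictly so along the rulings. Hence $dd^c(\log\nu+\nu)$ extends to a K\"ahler form on $\overline T\setminus F$.

For small $\eps'>0$, the function $\varphi'=-\frac72\gamma+\eps'(\log\nu+\nu)$ is larger than $\varphi$ near $\{\varphi=-4\gamma\}$ and smaller near $\{\varphi=-3\gamma\}$. Use $\varphi$ on $\{\varphi\ge-3\gamma\}$, a regularized maximum of $\varphi$ and $\varphi'$ between these two level sets, and $\varphi'$ on the rest of $T$. This defines a metric on $L$ over $T$ whose curvature form extends to a K\"ahler form $\tilde\omega$ on $\overline T$.

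The Ricci curvature of $\tilde\omega$ is bounded, so $L^k\otimes K_T^{-1}$ has curvature at least $\tilde\omega$ for large $k$. As the complement of a divisor in a projective surface, $T$ also carries a complete K\"ahler metric. Under these hypotheses the H\"ormander--Demailly theorem~\cite[Theorem VIII.6.1]{Demailly} states that every $\dbar$--closed $L^2$ form $\alpha$ of type $(0,1)$ with values in $L^k$ equals $\dbar v$ for some $v$ with $\|v\|_{L^2}\le C\|\alpha\|_{L^2}$. The norms are those of $\tilde\omega$.

Let $\xi'$ be the sum of the terms of $\xi_1$ centered in $\{\varphi\ge-\gamma\}$. We may assume that the cut-off radius of the peak sections is so small that $\xi'$ is supported in $\{\varphi>-2\gamma\}$ and $\xi_1-\xi'$ is supported in $\{\varphi<-\gamma/2\}$. Then $\xi_1-\xi'$ is negligible, and $\dbar\xi'=O(e^{-k/C})$ on $T$. Solving $\dbar v=\dbar\xi'$ gives a holomorphic pair
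$$(P,Q)=\xi'-v$$
on $T$. By elliptic estimates on unit balls, $v$ and its derivatives are $O(e^{-k/C})$ on $\{\varphi\ge-3\gamma\}$.

Let $\beta$ be supported in $\{\varphi>-3\gamma\}$ and equal to $1$ on $\{\varphi\ge-2\gamma\}$, and put $N_1=\{\varphi\ge-\gamma\}$. Write $s$ for the pair $s_\tau$ at $\tau=1$. Both $\xi_1-\beta\cdot(P,Q)$ and $(1-\chi(\varphi))s_0^{k-1}s$ are negligible. So $\xi_{1,0}$ differs by a negligible pair from
$$s_0^{k-1}s+\beta\cdot(P,Q),$$
which is the pair $s^{P,Q}$ of \eqref{eq:stab}.

The pair $(P,Q)$ is small for large $k$, since it is bounded with its derivatives on the collar, while $|s_0^k|\ge e^{k\gamma/2}$ there. It is good because $\delta(s^{P,Q})>0$ on $N_1$, by (a) and (b). Hence $s^{P,Q}$ is a stabilization $\sigma_kf$.

Its exceptional points are its critical points. These lie in $N_1$ or at the critical points of $s$, and near them the pair and the charts are holomorphic. By the last part of Lemma~\ref{l:straight}, $s^{P,Q}$ is isotopic to its straightening, and so to the Donaldson pencil.
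\end{proof}

We can now prove the main result.

\begin{mainagain}
Let $f$ and $f'$ be Lefschetz pencils on a closed 4--manifold $X$. Then $\Omega(f)$ and $\Omega(f')$ agree up to a positive scale factor if and only if $\sigma_kf$ and $\sigma_lf'$ are isotopic for some $k$ and $l$.
\end{mainagain}

\begin{proof}
If $\sigma_kf$ and $\sigma_lf'$ are isotopic, then $k\Omega(f)=l\Omega(f')$ by Proposition~\ref{prop:laws}.

Conversely, suppose that $\Omega(f)$ and $\Omega(f')$ agree up to scale. Both cohomology classes are integral, so $d\,\Omega(f)=d'\,\Omega(f')$ for some positive integers $d$ and $d'$. Multiplying both by the order of the torsion subgroup of $H^2(X;\Z)$, we may assume that $L^d\cong(L')^{d'}$. By Theorem~\ref{thm:don}, for large $j$ the pencils $\sigma_{jd}f$ and $\sigma_{jd'}f'$ are both isotopic to Donaldson pencils of degree $j$ for this line bundle and this isotopy class of forms. By Proposition~\ref{prop:don} they are isotopic to each other for all large $j$.
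\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
An admissible factorization determines a pencil, and hence a symplectic manifold. Up to scale, this manifold is unchanged by the three moves, by Propositions~\ref{prop:laws} and~\ref{prop:word}. Every rational symplectic form arises up to scale, by Proposition~\ref{prop:don}.

If two factorizations give the same symplectic manifold up to scale, use a symplectomorphism to place both pencils on it. By Theorem~\ref{thm:main} they have isotopic stabilizations. The factorizations of these stabilizations differ by Hurwitz moves and conjugation.
\end{proof}

\section{Examples and consequences}
\label{sec:examples}

\subsection{Plane curves}
Let $f$ be a pencil of lines on $\CP^2$. Then $T$ is the complement of a point, and sections of $L^k$ over $T$ are homogeneous polynomials of degree $k$. Since $f$ has no critical points, the cut-off in \eqref{eq:stab} can be removed. So $\sigma_kf$ is a generic pencil of curves of degree $k$.

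In general, a pencil of type $(g,n)$ has $e(X)+n+4g-4$ critical points, where $e(X)$ is the Euler characteristic. By \eqref{eq:type}, the word $U$ has length
$$3(k^2-1)n+2(k-1)(2g-2-n).$$
For $(g,n)=(0,1)$ this is the classical number $3(k-1)^2$ of nodal curves in a pencil.

\subsection{Repeated doubling}
The question in~\cite{AKdouble} is phrased in terms of repeated doubling. Here doubling means $\sigma_2$; we do not use the explicit word computed there. It is defined when $n>g$, and in particular on every stabilized pencil. By \eqref{eq:laws}, doubling $j$ times gives $\sigma_{2^j}$. Theorem~\ref{thm:don} and Proposition~\ref{prop:don} therefore give the following.

\begin{corollary}
A pencil with $n>g$ becomes a Donaldson pencil after sufficiently many doublings. Two such pencils with the same fiber class in $H_2(X;\Z)$ become isotopic after sufficiently many doublings if and only if their symplectic forms are isotopic.
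\end{corollary}

\subsection{Recognizing K\"ahler forms}
Smith observed that the Donaldson pencils of a symplectic form give obstructions to its being K\"ahler~\cite{Smith}. The same test can now start from any pencil, and it is exact.

\begin{corollary}
For a Lefschetz pencil $f$, the following are equivalent.
\begin{enumerate}
\item $\Omega(f)$ contains a K\"ahler form.
\item $\sigma_kf$ is isotopic to a holomorphic pencil for all large $k$.
\item $\sigma_kf$ is isotopic to a holomorphic pencil for some $k$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assume (1), and apply Section~\ref{sec:nearly} with $I_\tau$ constant and integrable and $\cK=X\times[0,1]$. The pair $\Psi(a)$ from Lemma~\ref{l:uniform} has $\dbar\Psi(a)=O(e^{-k/C})$. By H\"ormander's estimate it is exponentially close to a holomorphic pair. By Lemma~\ref{l:straight}, this is a Lefschetz pencil isotopic to the Donaldson pencil. So (2) follows from Theorem~\ref{thm:don}, and clearly (2) implies (3).

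Assume (3). The line bundle of the holomorphic pencil has positive square. It has positive degree on every curve not contained in a fiber, and on every component of a fiber by Definition~\ref{def:pencil}(3). So it is ample by the Nakai--Moishezon criterion. The pencil is tame for any K\"ahler form in its class, and by Theorem~\ref{thm:gompf} such a form represents $k\Omega(f)$.
\end{proof}

\end{document}
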